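\documentclass{amsproc}

\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\numberwithin{equation}{section}
\DeclareMathOperator{\PL}{PL}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\id}{id}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Tor{\mathbb{T}}
\newcommand\Free{\mathbf{F}}
\newcommand\G{\mathcal{G}}
\newcommand{\qedcited}{\hfill\ensuremath{\triangle}}

\begin{document}

\title[Groups without Free Subgroups or Invariant Measures]{Groups of
Homeomorphisms without Free Subgroups or Invariant Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  This paper shows that the Ghys--Margulis alternative for homeomorphisms of
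  the circle does not extend to manifolds of higher dimension. We construct a
  finitely generated group of piecewise linear homeomorphisms of a closed
  $3$-manifold that has no non-abelian free subgroup and preserves no
  probability measure. Bi-Lipschitz examples exist on every closed connected
  manifold of dimension at least five and Euler characteristic zero, for
  instance on the $5$-sphere. The groups consist of maps of bounded activity
  along the orbits of a reversible flow.
\end{abstract}

\maketitle

\section{Introduction}
In the theory of groups acting on the circle, the role of the Tits alternative
is played by a theorem of Margulis \cite{Margulis}, conjectured by Ghys (see
\cite{Ghys}): a group of circle homeomorphisms contains a non-abelian free
subgroup or preserves a probability measure. Similar alternatives hold for
dendrites \cite{DM} and for certain groups acting on Cantor subsets of the line
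\cite{HM,MM}. The extension to compact manifolds of higher dimension is a
conjecture attributed to Ghys, usually formulated for diffeomorphisms (see
\cite{Fisher,HM}). To our knowledge, no counterexample was known on any closed
manifold, even for homeomorphisms.

A counterexample has to be a non-amenable group without free subgroups. Such
groups do act on the circle: there are the piecewise projective groups of Monod
\cite{Monod}, and Thompson's group $F$, whose non-amenability was recently
announced by OpenAI (see \cite{KL}). But these actions have a global fixed
point, and the argument of Brin and Squier \cite{BS} that excludes free subgroups
depends on it. Following work of Hyde and Lodha \cite{HL}, Matte Bon and
Triestino \cite{MBT} introduced groups that act piecewise linearly along the
orbits of a flow with totally disconnected transversal. These have no global
fixed point, but they contain free subgroups. Variants that commute with a time
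reversal appear in \cite{LBMB}.

Our construction has a parallel in Reinke's work on iterated monodromy groups of exponential
maps \cite{Reinke}. His groups act on trees in which the children of a vertex
form a copy of $\Z$. The infinite alphabet is kept under control by
\emph{bounded activity} in the sense of Sidki \cite{Sidki}: on each level, a
generator has only boundedly many non-trivial sections. Relations are then
obtained by shifting supports until they are disjoint \cite[Section~6]{Reinke}.
We use the term bounded activity for an analogous condition on the orbits of a flow, with
breakpoints as the active places. The bound on the activity is what allows a
single relation to hold on uncountably many orbits at once.

In this paper, we show that for homeomorphisms the alternative fails in every
dimension $n\geq3$. There is a finitely generated group of piecewise linear
homeomorphisms of a closed $n$-manifold that acts minimally, has no non-abelian
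free subgroup and preserves no probability measure. For $n\geq5$, we find
bi-Lipschitz examples on every closed connected $n$-manifold of Euler
characteristic zero. The new ingredient is topological. We choose the flow so
that, by an argument of Borsuk--Ulam type, any \emph{two} elements of the group
have a common fixed point, although the whole group has none. Our groups do not
consist of diffeomorphisms, and we do not settle the smooth conjecture or the
case of surfaces.

We construct the flows in section 2. In section 3 we define groups of bounded
activity along a flow and prove a uniform version of the Brin--Squier theorem.
Explicit generators that admit no common invariant measure are given in
section 4, see Theorem~\ref{thm:measure} and Example~\ref{exa:four}. Common fixed
points are studied in section 5. They are used in section 6 to exclude free
subgroups (see Theorem~\ref{thm:free}), and our main result,
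Theorem~\ref{thm:main}, follows.

\section{Dynamics of Reversible Flows}

\subsection{General flows}
Throughout, $M$ is a closed connected smooth manifold and $\varphi=(\varphi^t)$
is the flow of a nowhere vanishing smooth vector field on $M$. A \emph{minimal
set} is a minimal non-empty closed invariant subset. Every non-empty closed
invariant set contains one.

\begin{lemma}\label{lem:return}
  Let $U\subset M$ be an open set that meets every minimal set. Then there is an
  $L>0$ such that $\varphi^{[0,L]}(x)$ meets $U$ for every $x\in M$.
\end{lemma}
\begin{proof}
  Otherwise there are points $x_n$ such that $\varphi^{[-n,n]}(x_n)$ misses $U$.
  The orbit closure of an accumulation point of $(x_n)$ then misses $U$, and it
  contains a minimal set.
\end{proof}

\begin{definition}\label{def:reversal}
  A \emph{reversal} of $\varphi$ is a pair $(K,\sigma)$, where $K\subset M$ is a
  closed invariant set containing all minimal sets, and $\sigma$ is a smooth
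  fixed point free involution of an open neighborhood of $K$, such that
  $\sigma(K)=K$ and
  \begin{equation*}
    \sigma(\varphi^t x)=\varphi^{-t}(\sigma x)\qquad\text{for all }x\in K,\ t\in\R.
  \end{equation*}
  A map $\Phi$ to a vector space is \emph{odd} if $\Phi\circ\sigma=-\Phi$. The
  reversal is \emph{essential} if every minimal set $\Lambda$ is
  $\sigma$-invariant and every continuous odd map $\Lambda\to\R^2$ has a zero.
\end{definition}

\begin{remark}\label{rem:aperiodic}
  A flow with an essential reversal has no periodic orbit. Indeed, a periodic
  orbit is a minimal set, so for $x$ on it we would have $\sigma x=\varphi^t x$
  for some $t$. Then $\sigma$ would fix $\varphi^{t/2}x$.
\end{remark}

\subsection{A nilflow}
Fix an irrational number $\alpha$ and consider the following two maps of the
torus $\Tor^2=\R^2/\Z^2$:
\begin{equation*}
  T(x,y)=(x+\alpha,\ y+2x+\alpha),\qquad a(x,y)=(-x,\ y+\tfrac12).
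\end{equation*}
We have $a^2=\id$ and $aTa=T^{-1}$. Let $N$ be the quotient of $\Tor^2\times\R$ by
the relation $[p,t+1]=[Tp,t]$. This is a closed orientable $3$-manifold, in fact
a Heisenberg nilmanifold. It is a quotient of $\R^3$ by a group of affine maps,
and piecewise linear maps of $N$ are understood with respect to this structure.
The formulas
\begin{equation*}
  \nu^s[p,t]=[p,t+s],\qquad \sigma[p,t]=[ap,-t]
\end{equation*}
define a flow and an involution on $N$, and $\sigma\nu^s=\nu^{-s}\sigma$.

\begin{lemma}\label{lem:nil}
  The flow $\nu$ is minimal, and $(N,\sigma)$ is an essential reversal of $\nu$.
\end{lemma}
\begin{proof}
  We have $T^n(x,y)=(x+n\alpha,\ y+2nx+n^2\alpha)$. By Weyl's equidistribution
  theorem every orbit of $T$ is dense, so $\nu$ is minimal.

  Suppose $\sigma$ fixes $[p,t]$, where $p=(x,y)$ and $0\leq t<1$. Then $t=0$ or
  $t=\frac12$. In the first case $ap=p$, which is impossible. In the second case
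  $ap=Tp$. This means that $2x+\alpha$ equals both $0$ and $\frac12$ modulo $1$,
  which is impossible as well.

  Now suppose $\Phi\colon N\to\R^2\setminus\{0\}$ is continuous and odd. Consider
  the loops $c(y)=[0,y,0]$ and $c'(x)=[x,0,0]$. The loop $c'$ is homotopic to
  $\nu^1\circ c'$, which is $x\mapsto[x+\alpha,2x+\alpha,0]$ and is homologous to
  $c'+2c$. So $2c=0$ in $H_1(N;\Z)$, and $\Phi\circ c$ has winding number zero.
  But $\Phi(c(y+\frac12))=-\Phi(c(y))$, so this winding number is odd, a
  contradiction.
\end{proof}

\subsection{Plugs}
We transplant the nilflow into other manifolds by the plug construction of Wilson
\cite{Wilson}, with $N$ in place of his tori. This subsection is not needed for
the three-dimensional example. We use three results from differential topology.

\begin{fact}\label{fact:top}
  \begin{enumerate}
  \item A closed connected manifold of Euler characteristic zero has a nowhere
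    vanishing smooth vector field (Hopf).
  \item Every closed orientable $3$-manifold embeds smoothly in $\R^5$
    \cite{Hirsch}. The normal bundle is an oriented plane bundle with zero Euler
    class, so it is trivial.
  \item Let a compact $m$-manifold be embedded in $\R^q\times\R$, with $q>m$ and
    with a nowhere tangent vector field. Then after an isotopy of the embedding
    and the field, the field is the last coordinate vector \cite{RS}.
    \qedcited
  \end{enumerate}
\end{fact}

\begin{lemma}\label{lem:plug}
  If $M$ has dimension $n\geq5$ and Euler characteristic zero, then $M$ carries a
  flow with an essential reversal.
\end{lemma}
\begin{proof}
  Let $B\subset\R^{n-4}$ be the closed unit ball and $B_0$ the closed ball of
  radius $\frac12$. We put $W=N\times B$ and call $N\times B_0$ the \emph{core}
  of $W$.

  By Fact~\ref{fact:top}, $N$ embeds in $\R^4\times\R$ so that its projection to
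  $\R^4$ is an immersion. The immersion is two-sided since $N$ is orientable.
  Thickening horizontally and multiplying by $\R^{n-5}$, we get an embedding of
  $W$ in $\R^{n-1}\times\R$ transverse to the vertical direction. The projection
  of the core to $\R^{n-1}$ has non-empty interior.

  Let $X_0$ be a nowhere vanishing vector field on $M$, with flow $\psi$. We claim
  that there are finitely many disjoint copies of $W$ in $M$, transverse to $X_0$,
  such that every forward orbit of $\psi$ meets one of their cores.

  To see this, choose finitely many compact transverse discs whose union meets
  every forward orbit. We may assume that each such disc $D$ lies in the interior
  of a transverse disc $D^+$ with an embedded flow box
  $\psi^{[0,\varepsilon]}(D^+)$. We treat the discs one after the other. The
  copies of $W$ chosen before $D$ form a compact transversal $C$, which meets each
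  orbit segment in a finite set. So every $p\in D$ has a neighborhood
  $\Delta\subset D^+$ and an open interval $J\subset(0,\varepsilon)$ such that
  $\psi^J(\Delta)$ misses $C$. By scaling and translating the embedding above, we
  find a transverse copy of $W$ in $\psi^J(\Delta)$ whose core projects onto a
  neighborhood of $p$ in $D^+$. Finitely many of these neighborhoods cover $D$. We
  make the corresponding copies disjoint by compressing them in the flow
  direction into pairwise disjoint subintervals of their intervals $J$. This
  proves the claim.

  For small $\delta>0$, the copies of $W$ thicken to disjoint flow boxes, the
  \emph{plugs}, with coordinates $(z,b,s)\in N\times B\times[-\delta,\delta]$ in
  which $X_0=\partial_s$. Choose smooth functions $u,v$ on
  $B\times[-\delta,\delta]$ as follows:
  \begin{itemize}
  \item $v\geq0$ is even in $s$, equals $1$ near the boundary, and vanishes
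    exactly on $B_0\times\{\pm\delta/2\}$;
  \item $u$ is odd in $s$, vanishes near the boundary, and equals $1$ on
    $B_0\times\{\delta/2\}$.
  \end{itemize}
  Let $Y$ be the vector field of $\nu$. In each plug we replace $X_0$ by
  $v\,\partial_s+u\,Y$. The resulting field vanishes nowhere. Let $\varphi$ be its
  flow.

  Inside a plug, $b$ is constant and $s$ is non-decreasing along orbits. An orbit
  entering at $(z,b,-\delta)$ with $b\notin B_0$ leaves at $(z,b,\delta)$, because
  $\int_{-\delta}^{\delta}u/v\,ds=0$. An orbit entering with $b\in B_0$ never
  leaves. So a forward orbit of $\varphi$ that is never trapped in a plug
  eventually follows an orbit of $\psi$ outside the plugs, without meeting a
  core. By the claim there is no such orbit. Along a trapped orbit, $s$ converges
  to a zero of $v(b,\cdot)$.

  It follows that the minimal sets of $\varphi$ are the sets
  $N\times\{b\}\times\{\pm\delta/2\}$ with $b\in B_0$, on which the field is
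  $\pm Y$. Let $K$ be their union, and let $\sigma$ act on the interior of each
  plug through the factor $N$. By Lemma~\ref{lem:nil}, this is an essential
  reversal.
\end{proof}

\section{Groups of Bounded Activity}

\subsection{Bounded activity on the line}
We call an increasing homeomorphism of $\R$ \emph{piecewise linear} if it is
locally affine outside a closed discrete set. The points where it is not locally
affine are its \emph{breakpoints}. We write $\Free_2$ for the free group of rank
two.

Brin and Squier \cite{BS} showed that any two such maps with finitely many
breakpoints satisfy a non-trivial relation. We need a relation that depends only
on the number of breakpoints. We obtain it by running their argument over a
non-archimedean field.

\begin{lemma}\label{lem:law}
  For every $k$ there is a non-trivial word $w_k\in\Free_2$ such that
  $w_k(f,g)=\id$ for all piecewise linear homeomorphisms $f,g$ of $\R$ with at
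  most $k$ breakpoints each.
\end{lemma}
\begin{proof}
  Suppose not. Let $I$ be the set of all such pairs $(f,g)$. For $w\neq1$ in
  $\Free_2$, the set $A_w=\{(f,g)\in I\colon w(f,g)\neq\id\}$ is non-empty.
  Finitely many non-trivial normal subgroups of $\Free_2$ have non-trivial
  intersection, and $A_{w'}\subset A_w$ if $w'\neq1$ lies in the normal closure of
  $w$. So there is an ultrafilter on $I$ containing all sets $A_w$.

  Let $R$ be the corresponding ultrapower of $\R$, an ordered field. The group
  $\Free_2$ acts coordinatewise on $R$ by increasing bijections, and the action is
  faithful by the choice of the ultrafilter. Each of the two generators is affine
  on the intervals cut out by at most $k$ points of $R$, which we call its
  breakpoints. Hence every element of $\Free_2$ is piecewise affine on $R$ with
  finitely many pieces.

  Call the convex hull of an orbit a \emph{block}. The blocks are invariant and
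  partition $R$. On a block that contains no breakpoint of the generators,
  $\Free_2$ acts by affine maps. The affine group is metabelian, so the second
  derived subgroup $\Free_2''$ acts trivially there. Thus $\Free_2''$ acts
  non-trivially on only finitely many blocks.

  Choose $h\neq1$ in $\Free_2''$ acting non-trivially on as few blocks as
  possible, and let $C$ be one of these blocks. It has no largest or smallest
  element, since such an element would be a global fixed point and hence a block
  on its own. Every element of $\Free_2$ agrees with a unique affine map on a
  final segment of $C$, and this defines a homomorphism to the affine group. The
  same holds for initial segments. So the points of $C$ moved by $h$ lie in an
  interval $[x,y]\subset C$.

  As $C$ is the convex hull of the orbit of $x$ and has no largest element, there
  is a $u\in\Free_2$ with $u(x)>y$. Then $h$ and $h'=uhu^{-1}$ have disjoint
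  supports in $C$. The commutator $[h,h']\in\Free_2''$ is trivial on $C$ and on
  every block where $h$ is trivial, so $[h,h']=1$ by the choice of $h$. Commuting
  elements of a free group lie in a cyclic subgroup, so $h^i=(h')^j$ for some
  $i,j\neq0$. But these two powers have disjoint non-empty supports in $C$, a
  contradiction.
\end{proof}

\subsection{Bounded activity along a flow}
From now on, $\varphi$ is a flow on $M$ with an essential reversal $(K,\sigma)$.
By Remark~\ref{rem:aperiodic}, the map $t\mapsto\varphi^t x$ is injective for
every $x$.

\begin{definition}\label{def:activity}
  Let $g\colon M\to M$ have the form $g(x)=\varphi^{\tau_g(x)}(x)$ for a
  continuous function $\tau_g\colon M\to\R$, the \emph{displacement} of $g$. The
  \emph{section} of $g$ at $x\in M$ is the map
  \begin{equation*}
    g_x\colon\R\to\R,\qquad g_x(t)=t+\tau_g(\varphi^t x).
  \end{equation*}
  We say that $g$ has \emph{bounded activity} if all sections are piecewise linear
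  homeomorphisms and the number of breakpoints of $g_x$ in $[0,1]$ is bounded
  independently of $x$. We denote the set of these maps by $\PL(\varphi)$.
\end{definition}

Sections are characterized by $g(\varphi^t x)=\varphi^{g_x(t)}(x)$, and they
satisfy
\begin{equation}\label{eq:cocycle}
  (gh)_x=g_x\circ h_x,\qquad g_{\varphi^s x}(t)=g_x(t+s)-s.
\end{equation}
By the second equation, the number of breakpoints of $g_x$ in an interval is
bounded in terms of $g$ and the length of the interval.

An element $g\in\PL(\varphi)$ is continuous and bijective on each orbit, so it is
a homeomorphism of the compact space $M$. Its inverse has displacement
$-\tau_g\circ g^{-1}$ and sections $g_x^{-1}$. As displacements are bounded
functions, products and inverses have bounded activity again. So $\PL(\varphi)$ is
a group. Note that $g$ fixes $x$ if and only if $\tau_g(x)=0$.

\begin{definition}
  We denote by $\G(\varphi,\sigma)$ the set of $g\in\PL(\varphi)$ such that
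  $\tau_g$ is odd on $K$.
\end{definition}

The condition is equivalent to $g_{\sigma x}(t)=-g_x(-t)$ for all $x\in K$ and
$t\in\R$. By \eqref{eq:cocycle}, $\G(\varphi,\sigma)$ is a subgroup of
$\PL(\varphi)$.

\section{Explicit generators}
Let $f_0,f_1$ be the standard generators of Thompson's group $F$ (see
\cite{CFP}), inverted if necessary and rescaled to an interval
$[-\varepsilon,\varepsilon]$. We only use that they are piecewise linear, that
$f_0(t)>t$ and $f_1(t)\geq t$ for $|t|<\varepsilon$, and that every orbit of
$\langle f_0,f_1\rangle$ in $(-\varepsilon,\varepsilon)$ is dense.

\begin{lemma}\label{lem:box}
  For every $x\in M$ there are an open flow box
  $O=\varphi^{(-\varepsilon,\varepsilon)}(D_0)$ containing $x$ and bi-Lipschitz
  elements $g_0,g_1\in\G(\varphi,\sigma)$ such that
  \begin{equation*}
    g_i(\varphi^t p)=\varphi^{f_i(t)}(p)\qquad\text{for all }p\in D_0,\ |t|<\varepsilon.
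  \end{equation*}
  For the nilflow on $N$, they can be chosen piecewise linear.
\end{lemma}
\begin{proof}
  Let $D$ be a small closed transverse disc centered at $x$, and suppose first
  that $x\in K$. The derivative of $\sigma$ at $x$ reverses the vector field, so
  $\sigma D$ is transverse too. As $\sigma x\neq x$, for small $D$ and
  $\varepsilon$ the flow boxes $\varphi^{[-\varepsilon,\varepsilon]}(D)$ and
  $\varphi^{[-\varepsilon,\varepsilon]}(\sigma D)$ are embedded and disjoint.

  Choose a Lipschitz function $\chi\colon D\to[0,2\varepsilon]$ that vanishes near
  $\partial D$ and equals $2\varepsilon$ on an open neighborhood $D_0$ of $x$ in
  $D$. For $f=f_i$, $p\in D$ and $|t|\leq\varepsilon$ we put
  \begin{equation*}
    \tau(\varphi^t p)=\min\{\chi(p),\,f(t)-t\},\qquad
    \tau(\varphi^{-t}\sigma p)=-\tau(\varphi^t p),
  \end{equation*}
  and we put $\tau=0$ outside the two boxes. This function is continuous. The
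  point $\varphi^t p$ lies in $K$ if and only if $p$ does, if and only if
  $\varphi^{-t}\sigma p$ does. In this case $\sigma$ exchanges $\varphi^t p$ and
  $\varphi^{-t}\sigma p$. So $\tau$ is odd on $K$.

  Let $g_i$ be the map with displacement $\tau$. In the first box, $g_i$ and its
  inverse are given by
  \begin{equation*}
    (p,t)\mapsto(p,\min\{t+\chi(p),f(t)\}),\qquad
    (p,t)\mapsto(p,\max\{t-\chi(p),f^{-1}(t)\}),
  \end{equation*}
  and in the second box by the mirror images of these formulas. So $g_i$ is
  bi-Lipschitz and has the required form on $O$. On each orbit segment crossing a
  box, it is piecewise linear with a bounded number of breakpoints. A segment of
  length one meets boundedly many of these crossings, so $g_i$ has bounded
  activity.

  If $x\notin K$, we choose the first box disjoint from $K$ and omit the second.
  For the nilflow, we take for $D$ a small triangle in a torus
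  $\Tor^2\times\{t\}$ and choose $\chi$ piecewise linear. Since $\sigma$ is affine,
  the formulas then define piecewise linear maps of $N$.
\end{proof}

\begin{theorem}\label{thm:measure}
  There is a finitely generated group $\Gamma\subset\G(\varphi,\sigma)$ of
  bi-Lipschitz homeomorphisms that preserves no Borel probability measure on $M$.
  Every closed $\Gamma$-invariant set is $\varphi$-invariant. For the nilflow on
  $N$, the group $\Gamma$ can be chosen piecewise linear.
\end{theorem}
\begin{proof}
  Cover $M$ by finitely many boxes $O$ as in Lemma~\ref{lem:box}, and let $\Gamma$
  be generated by the corresponding elements. Suppose $\mu$ is an invariant
  probability measure. Each box $O$ is invariant under its element $g_0$, and the
  coordinate $t$ is a bounded function on $O$ with $t\circ g_0>t$ everywhere. Since
  $\int_O t\circ g_0\,d\mu=\int_O t\,d\mu$, we get $\mu(O)=0$. Hence $\mu(M)=0$, a
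  contradiction.

  If a closed $\Gamma$-invariant set contains a point $\varphi^t p$ of a box, then
  it contains the whole segment $\varphi^{(-\varepsilon,\varepsilon)}(p)$. So it
  meets every flow line in a set of times that is open and closed.
\end{proof}

\begin{example}\label{exa:four}
  On $N$, four generators suffice to exclude invariant measures. Let $\|y\|$ be
  the distance from $y$ to $\Z$, and put $c_0(y)=\frac14-\|y\|$ and
  $c_1(y)=c_0(y+\frac14)$. These functions have no common zero, and
  $c_i(y+\frac12)=-c_i(y)$.

  For $j\in\{0,1\}$, every point of $N$ has a representative in the slab
  $|t-\frac j2|\leq\frac12$. On this slab, for $i\in\{0,1\}$, we define
  \begin{equation*}
    \tau_{ij}[x,y,t]=\med\{-r,\ c_i(y+jx),\ r\},\qquad
    r=\tfrac12\left(\tfrac12-\left|t-\tfrac j2\right|\right),
  \end{equation*}
  where $\med$ is the middle one of three numbers. This function vanishes on the
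  boundary of the slab, so it is well defined on $N$. Its slopes in $t$ are $0$ and
  $\pm\frac12$. In slab coordinates, $\sigma$ replaces $t$ by $j-t$ and adds
  $\frac12$ to $y+jx$, so $\tau_{ij}$ is odd. Thus $\tau_{ij}$ is the displacement
  of a piecewise linear element $g_{ij}\in\G(\nu,\sigma)$.

  The sets $\{\tau_{ij}>0\}$ and $\{\tau_{ij}<0\}$ are $g_{ij}$-invariant, and
  $g_{ij}$ changes $t$ strictly monotonically on each of them. As in the last
  proof, they are null sets for every $g_{ij}$-invariant probability measure. These
  eight sets cover $N$, so $\langle g_{00},g_{10},g_{01},g_{11}\rangle$ preserves
  no probability measure.
\end{example}

\section{Fixed Points}
The next lemma is the only place where we use the zeros of odd maps provided by
Definition~\ref{def:reversal}.

\begin{lemma}\label{lem:common}
  Any two elements $g,h\in\G(\varphi,\sigma)$ have a common fixed point in every
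  minimal set.
\end{lemma}
\begin{proof}
  The restriction of $(\tau_g,\tau_h)$ to a minimal set is a continuous odd map to
  $\R^2$, so it has a zero.
\end{proof}

A single fixed point lies on only one orbit, and the other orbits need not contain
any common fixed point of $g$ and $h$. Bounded activity lets us pass from a point
to an open set.

\begin{lemma}\label{lem:local}
  For $g,h\in\PL(\varphi)$ there is a non-trivial word $w\in\Free_2$ such that
  $w(g,h)$ is the identity in a neighborhood of every common fixed point of $g$
  and $h$.
\end{lemma}
\begin{proof}
  For $x\in M$, let $\tilde g_x$ be the homeomorphism of $\R$ that agrees with
  $g_x$ on $[-1,1]$ and has slope one outside this interval. Define $\tilde h_x$ in
  the same way. By bounded activity, all these maps have at most $k$ breakpoints,
  where $k$ does not depend on $x$. Let $w=w_k$ be the word from
  Lemma~\ref{lem:law}.

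  Let $x_0$ be a common fixed point. Denote by $v_0=\id,v_1,\dots,v_\ell=w(g,h)$
  the elements obtained by applying the letters of $w(g,h)$ one after the other.
  The continuous functions $\tau_{v_j}$ vanish at $x_0$, so on a neighborhood $U$
  of $x_0$ they all have absolute value less than $1$.

  Let $x\in U$. By \eqref{eq:cocycle}, the successive images of $0$ under the
  letters of $w(g_x,h_x)$ are the numbers $\tau_{v_j}(x)\in(-1,1)$. Each step, by a
  letter or by an inverse letter, thus starts and ends in $(-1,1)$. It is therefore
  unchanged if we replace $g_x,h_x$ by $\tilde g_x,\tilde h_x$. Hence
  \begin{equation*}
    \tau_{w(g,h)}(x)=w(g_x,h_x)(0)=w(\tilde g_x,\tilde h_x)(0)=0.\qedhere
  \end{equation*}
\end{proof}

A second use of bounded activity takes us from an open set to all of $M$.

\begin{lemma}\label{lem:global}
  Suppose $g,h\in\PL(\varphi)$ are both the identity on an open set $U$ that meets
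  every minimal set. Then $w(g,h)=\id$ for some non-trivial word $w\in\Free_2$.
\end{lemma}
\begin{proof}
  Let $L$ be as in Lemma~\ref{lem:return}. For every $x\in M$ there are times
  $s\in[-L,0]$ and $s'\in[0,L]$ with $\varphi^s x,\varphi^{s'}x\in U$. The sections
  $g_x$ and $h_x$ fix $s$ and $s'$. Let $\hat g_x$ and $\hat h_x$ agree with them on
  $[s,s']$ and be the identity elsewhere. As $s'-s\leq2L$, these maps have at most
  $k$ breakpoints, where $k$ does not depend on $x$. Since $0\in[s,s']$,
  Lemma~\ref{lem:law} gives
  \begin{equation*}
    \tau_{w_k(g,h)}(x)=w_k(g_x,h_x)(0)=w_k(\hat g_x,\hat h_x)(0)=0
  \end{equation*}
  for every $x\in M$.
\end{proof}

\section{Group theoretic properties}

\begin{theorem}\label{thm:free}
  For every flow with an essential reversal, the group $\G(\varphi,\sigma)$ has no
  non-abelian free subgroup.
\end{theorem}
\begin{proof}
  Suppose $g,h\in\G(\varphi,\sigma)$ freely generate a subgroup $H$, and let $Z$ be
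  the set of their common fixed points. By Lemma~\ref{lem:common}, $Z$ meets every
  minimal set. By Lemma~\ref{lem:local}, there is a non-trivial $u\in H$ that is
  the identity in a neighborhood of $Z$. As $H$ fixes $Z$ pointwise, every
  $H$-conjugate of $u$ has the same property.

  The free group $H$ has no non-trivial abelian normal subgroup, so some conjugate
  $v$ of $u$ does not commute with $u$. Two non-commuting elements of a free group
  satisfy no non-trivial relation. But $u$ and $v$ are both the identity on an open
  set containing $Z$, so they do satisfy one by Lemma~\ref{lem:global}.
\end{proof}

\begin{theorem}\label{thm:main}
  \begin{enumerate}
  \item For every $n\geq3$, the closed $n$-manifold $N\times\Tor^{n-3}$ admits a
    finitely generated group of piecewise linear homeomorphisms that acts
    minimally, has no non-abelian free subgroup and preserves no Borel probability
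    measure.
  \item Every closed connected smooth manifold of dimension at least five and Euler
    characteristic zero admits a finitely generated group of bi-Lipschitz
    homeomorphisms that has no non-abelian free subgroup and preserves no Borel
    probability measure.
  \end{enumerate}
\end{theorem}
\begin{proof}
  By Lemma~\ref{lem:nil}, Theorems~\ref{thm:measure} and~\ref{thm:free} apply to
  the nilflow. They give a piecewise linear group $\Gamma$ acting on $N$, and the
  action is minimal because $\nu$ is. This proves (1) for $n=3$.

  For $n>3$, let $\Gamma\times\Z$ act on $N\times\Tor^{n-3}$, where $\Z$ acts by a
  minimal translation of the torus. This action is piecewise linear and minimal. An
  invariant probability measure would project to a $\Gamma$-invariant one on $N$. A
  non-abelian free subgroup would meet the central factor $\Z$ trivially, so it
  would embed in $\Gamma$.

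  Part (2) follows from Lemma~\ref{lem:plug} together with
  Theorems~\ref{thm:measure} and~\ref{thm:free}.
\end{proof}

Part (2) covers all closed connected smooth manifolds of odd dimension at least
five, in particular the spheres $S^5,S^7,\dots$, and all tori of dimension at least
five.

\begin{remark}
  An amenable group acting on a compact space preserves a probability measure, so
  all these groups are non-amenable. In particular, the four maps in
  Example~\ref{exa:four} generate a non-amenable group without free subgroups. The
  proof does not rely on the non-amenability of any other group. By
  Lemma~\ref{lem:common}, every two-generated subgroup of $\G(\varphi,\sigma)$
  preserves a Dirac measure, so examples inside these groups need at least three
  generators.
\end{remark}

\section{Outlook}
The conjecture for diffeomorphisms is not decided by our construction. The proof of
Lemma~\ref{lem:law} uses that the affine group is solvable. If the breakpoints are
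smoothed out, then Lemma~\ref{lem:common} remains true, but the germs at a common
fixed point need no longer satisfy a relation. Our examples do show that a proof of
the smooth conjecture has to use more than Lipschitz bounds.

Among the dimensions, only two is left: the alternative holds for the circle by
Margulis's theorem, and it fails from dimension three on. We do not know whether it
holds for homeomorphisms of closed surfaces.

Finally, our groups move points along a nowhere vanishing vector field, which
forces the Euler characteristic to vanish. It would be interesting to know whether
there are examples on even-dimensional spheres. The case of $S^3$ is also open to
us, since the plugs of Lemma~\ref{lem:plug} need five dimensions.

\end{document}
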